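\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\P{{\mathsf P}}
\def\E{{\mathsf E}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cJ{\mathcal{J}}
\def\cT{\mathcal{T}}
\def\one{\mathbf{1}}
\def\eps{\varepsilon}

\begin{document}
\title[Weakly VRRW on $\ZZ^d$]{Weakly Vertex-Reinforced Random Walk on $\ZZ^d$:\\ almost sure positive recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Vertex-Reinforced Random Walk (VRRW) with weights $w(n)=(a+n)^\alpha$, $1/2<\alpha<1$, which are too weak to trap it on a finite set. We prove that on $\ZZ^d$, in every dimension, the walk a.s.\ visits every site with positive lower frequency. This holds in two regimes: for the standard weight $(1+n)^\alpha$ when $\alpha$ is close to $1$, and for every $\alpha\in(1/2,1)$ when $a$ is small. In the same regimes, on any graph of bounded degree, the most visited site a.s.\ receives a positive fraction of the time. The proof uses a local Lyapunov function, an electrical network that evolves with the walk, and a reflection argument for a limiting differential equation.
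\end{abstract}

\maketitle

\section{Introduction}

We study the Vertex-Reinforced Random Walk (VRRW) in the weakly reinforced regime, with weights
$$w(n):=(a+n)^\alpha,\qquad 1/2<\alpha<1,\quad 0<a\le 1.$$
Let $G$ be a connected simple graph with at least two vertices and with degrees bounded by $D\ge2$. The walk $(X_n)_{n\ge0}$ starts from a fixed vertex and satisfies
$$\P(X_{n+1}=y\mid\cF_n)=\frac{w(Z_n(y))}{\sum_{z\sim X_n}w(Z_n(z))}\,\one_{\{y\sim X_n\}},$$
where $Z_n(y):=\sum_{k=0}^n\one_{\{X_k=y\}}$ and $\cF_n=\sigma(X_0,\dots,X_n)$.

The model is due to Pemantle \cite{P}, and most of what is known concerns $\alpha\ge1$. For $\alpha>1$, Bena\"im, Raimond and Schapira \cite{BRS} showed that the range is a.s.\ finite on every graph of bounded degree (see also \cite{CT}). For $\alpha=1$, localization was proved in \cite{PV,T} on $\ZZ$, and with positive probability on general graphs in \cite{V,BT}. For $\alpha<1$, Volkov \cite{V2} proved that the walk on $\ZZ$ cannot localize, and conjectured that it is recurrent. This was established for $\alpha<1/2$ by Chen and Kozma \cite{CK} and by Singh \cite{Si}, following Schapira \cite{Sch}. Their arguments are one-dimensional. A condensation transition on regular trees is studied in \cite{KJ}. We know of no recurrence result in the literature for these weights on $\ZZ^d$ with $d\ge2$.

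\medskip
Our main result gives recurrence, in a strong form, in all dimensions.

\begin{theorem}\label{main}
For every $D\ge 2$ there are $\alpha_0(D)<1$ and, for each $\alpha\in(1/2,1)$, a number $a_0(\alpha,D)>0$ with the following property. Assume that
\begin{equation}\label{hyp}
\text{either}\quad a=1\ \text{ and }\ \alpha_0(D)\le\alpha<1,\qquad\text{or}\quad 1/2<\alpha<1\ \text{ and }\ a\le a_0(\alpha,D).
\end{equation}
\begin{itemize}
\item[(i)] If $G=\ZZ^d$, with $2d\le D$, then the walk is a.s.\ positive recurrent, in the sense that
$$\liminf_{n\to\infty}\frac{Z_n(x)}n>0\quad\text{for all }x\in\ZZ^d,\qquad\text{and}\qquad\lim_{r\to\infty}\ \limsup_{n\to\infty}\sum_{|x|>r}\frac{Z_n(x)}n=0.$$
\item[(ii)] If $G$ is any graph with degrees bounded by $D$, then a.s.
$$\liminf_{n\to\infty}\ \max_x\frac{Z_n(x)}n>0\qquad\text{and}\qquad\#\{X_0,\dots,X_n\}=n^{o(1)}.$$
\end{itemize}
\end{theorem}

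Thus when $\alpha$ drops below $1$ the finite trap is replaced by a bump of local time whose tails cover the whole lattice. In particular the walk is recurrent for $d\ge3$, where simple random walk is transient.

The second case of \eqref{hyp} parallels the theorem of Angel, Crawford and Kozma \cite{ACK} and Sabot and Tarr\`es \cite{ST}, according to which the linearly edge-reinforced walk with small initial weights is recurrent in every dimension. Those proofs use the representation of the walk as a mixture of Markov chains, which is not available here. In the first case of \eqref{hyp} the initial weight is not small. We expect (i) to hold for all $a>0$ and $1/2<\alpha<1$, but we do not prove this. Nor do we prove that $Z_n/n$ converges.

The stochastic approximation method of \cite{P,BRS} requires the walk to mix much faster than the weights change. On an infinite graph this is not known in advance, and we use instead a Lyapunov function which needs no mixing. The proof borrows several ideas. Time-dependent harmonic functions were used for walks in changing environments in \cite{ABGK}. The martingales of Lemma \ref{clock}(i) are variants of those of \cite{PV,T}. The rescaling and the energy in Section \ref{sec-ode} are modelled on the work of Giga and Kohn \cite{GK} on blow-up for semilinear heat equations. Reflections were used to confine blow-up sets by Friedman and McLeod \cite{FM}. The only theorem on reinforced walks that we use is the trapping result of \cite{V,BT} for $\alpha=1$, recalled in Section \ref{sec-trap}.

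Section \ref{sec-lyap} introduces the Lyapunov function and reduces (ii) to the boundedness of one sequence $(S_n)$. Section \ref{sec-cond} proves this boundedness under \eqref{hyp}. Section \ref{sec-ode} derives from it a limiting differential equation, on any graph. Section \ref{sec-Zd} studies this equation on $\ZZ^d$ and proves (i).

\section{A Lyapunov function for VRRW}\label{sec-lyap}

\subsection{Notation}
Set
$$\beta:=\frac1{2\alpha-1},\qquad\gamma:=\frac\alpha{1-\alpha},\qquad\kappa:=(1-\alpha)\beta,$$
so that $\beta,\gamma>1$ and $\alpha\beta=\kappa+1=\gamma\kappa$. We write $\E_k$ for $\E[\,\cdot\mid\cF_k]$ and $B(x,r)$ for the closed ball in the graph distance. Define
$$m_n(x):=w(Z_n(x)),\qquad N_n(x):=\sum_{y\sim x}m_n(y),\qquad\lambda_n(x):=N_n(x)\,(a+Z_n(x))^{\alpha-1}.$$
We call $\lambda_n(x)$ the \emph{level} of $x$. The values seen by the walk at a time $k\ge1$ are denoted by
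$$\zeta_k:=a+Z_k(X_k),\qquad M_k:=\zeta_k^\alpha,\qquad N_k:=N_k(X_k),\qquad\nu_k:=\lambda_k(X_k).$$
Note that $N_{k+1}=N_k(X_{k+1})\ge M_k$.

Every visit to $x$ after time $0$ follows a visit to a neighbour of $x$. Hence $m_n(x)\le2N_n(x)$ and $N_n(x)\ge1$ whenever $n\ge1$ and $Z_n(x)\ge1$. In particular, for $k\ge1$,
\begin{equation}\label{basic}
M_k\le2N_k,\qquad\tfrac12N_k^{1/(\alpha\beta)}\le\nu_k\le N_k,\qquad M_kN_k=\zeta_k\nu_k.
\end{equation}
All our estimates will be expressed through
$$S_n:=\E\sum_{k=1}^n\zeta_k^{-1}\nu_k^{-\beta}.$$
In this section the constants $c,C>0$ depend on $\alpha$ and $D$, but not on $a$, $G$ or $n$. The term $k=1$ shows that $S_n\ge c$.

\subsection{The energy}
Let
$$\cE_n:=\sum_{x:\,Z_n(x)\ge1}(a+Z_n(x))\,\lambda_n(x)^{-\beta}.$$
Let $I_{k+1}$ be the indicator that $Z_k(X_{k+1})\ge1$, and put $\nu^-_{k+1}:=\lambda_k(X_{k+1})$. With $\omega(t):=\min(|t-1|,(t-1)^2)$, define
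$$d_k:=\E_k\big[I_{k+1}\,(\nu_{k+1}^-)^{-\beta}\,\omega(\nu_k/\nu^-_{k+1})\big].$$

\begin{lemma}\label{energy}
For all $n\ge1$ and $K>0$,
\begin{equation}\label{count}
\E\,\cE_n+\E\sum_{k=1}^nd_k\le CS_n,\qquad\E\,\#\{1\le k\le n:\nu_k\le K\}\le CK^\beta S_n.
\end{equation}
The constant $C$ stays bounded as $\alpha\to1$. If $\sup_nS_n<\infty$, then $\sup_n\cE_n<\infty$ a.s.
\end{lemma}

\begin{proof}
Let $\varphi(\lambda)$ be either $\lambda^{-\beta}$ or $\lambda^{-\beta}-(\lambda+K)^{-\beta}$. Both functions are positive, decreasing and convex, and $|\lambda^j\varphi^{(j)}(\lambda)|\le C\lambda^{-\beta}$ for $j\le2$. Define $\cE_n^\varphi$ like $\cE_n$, with $\varphi(\lambda_n(x))$ in place of $\lambda_n(x)^{-\beta}$. Set $\eps_k:=\zeta_k^{-1}\nu_k^{-\beta}$ and $\chi(\lambda):=\varphi(\lambda)-\lambda\varphi'(\lambda)$.

Let $k\ge2$. Between times $k-1$ and $k$, only the terms of $X_k$ and of its neighbours change. By Taylor's formula for $z\mapsto z\varphi(N_kz^{\alpha-1})$, the term of $X_k$ changes by
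$$\varphi(\nu_k)-(1-\alpha)\nu_k\varphi'(\nu_k)+O(\eps_k).$$
This is also true at a first visit, since then $\zeta_k\le2$. For $y\sim X_k$, the sum $N(y)$ increases by at least $\alpha\zeta_k^{\alpha-1}$. By convexity, the terms of the neighbours change in total by at most
$$\alpha\zeta_k^{\alpha-1}\sum_{y\sim X_k,\ Z_k(y)\ge1}m_k(y)\varphi'(\lambda_k(y))=\alpha\,\E_k\big[I_{k+1}\,\nu_k\,\varphi'(\nu^-_{k+1})\big].$$
Now $u\varphi'(v)=\varphi(u)-\chi(v)-b(u,v)$, where $b(u,v):=\varphi(u)-\varphi(v)-\varphi'(v)(u-v)\ge0$. Moreover $|I_{k+1}\chi(\nu_{k+1}^-)-\chi(\nu_{k+1})|\le C\eps_{k+1}$. Hence, with $\psi(\lambda):=-\varphi(\lambda)-\lambda\varphi'(\lambda)/\beta$,
\begin{multline}\label{onestep}
\cE_k^\varphi-\cE_{k-1}^\varphi\le\alpha\chi(\nu_k)-\alpha\E_k\chi(\nu_{k+1})\\
-\psi(\nu_k)-\alpha\E_k\big[I_{k+1}b(\nu_k,\nu_{k+1}^-)\big]+C\eps_k+C\E_k\eps_{k+1}.
\end{multline}
Take expectations and sum over $k$. The terms in $\chi$ telescope, and the boundary terms are bounded. For the first choice of $\varphi$ we have $\psi=0$ and $b(u,v)\ge\frac12v^{-\beta}\omega(u/v)$. For the second we have $\psi(\lambda)=K(\lambda+K)^{-\beta-1}$. This proves \eqref{count}.

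If $(S_n)$ is bounded, \eqref{onestep} shows that $\cE_k+\alpha\E_k\chi(\nu_{k+1})$ is a nonnegative supermartingale up to errors with finite expected sum. It therefore converges a.s.
\end{proof}

\subsection{The range}
The next lemma controls the sites with few visits.

\begin{lemma}\label{volume}
For every $b>0$ there is $C_b=C_b(\alpha,D)$ such that
$$\E\sum_{k=1}^n\zeta_k^{-1}N_k^{-b}\le C_bS_n.$$
\end{lemma}

\begin{proof}
We may assume that $p:=b/2<1$. Choose $q$ with $p<q<\min(1,\gamma p)$. Below $K$ and $L$ run over $1,2,4,\dots$ Let
$$z_K(x):=\#\{1\le k\le n:X_k=x,\ N_k\le K\},\qquad\Psi:=\E\sum_{x,K}K^{-p}z_K(x)^{(1-\alpha)q}<\infty.$$
Since $N_k(x)$ is nondecreasing, $z_K(x)$ counts an initial segment of the visits to $x$. By \eqref{basic}, $z_K(x)\le(2K)^{1/\alpha}$.

We have $z_K(y)^{1-\alpha}\le CA+\one_{\{y=X_1\}}$, where
$$A:=\sum_{k=1}^{n-1}\frac{\one_{\{X_{k+1}=y,\ N_k(y)\le K\}}}{m_k(y)}.$$
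The compensator of this sum is
$$\tilde A=\sum_{k=1}^{n-1}\frac{\one_{\{X_k\sim y,\ N_k(y)\le K\}}}{N_k}\le\sum_{x\sim y}\sum_L\frac2L\min\big(z_L(x),K^{1/\alpha}\big).$$
Lenglart's inequality \cite{Le} gives $\E A^q\le\frac{2-q}{1-q}\,\E\tilde A^q$. Since $\sum_KK^{-p}\min(z,K^{1/\alpha})^q\le Cz^{q-\alpha p}$, we obtain
$$\Psi\le C+C_1\,\E\sum_{x,L}L^{-p}z_L(x)^{(1-\alpha)q}\Big(\frac{z_L(x)^\alpha}L\Big)^{q-p}.$$

Choose $\delta$ with $C_1\delta^{q-p}=1/2$. The terms with $z_L(x)^\alpha\le\delta L$ contribute at most $\Psi/2$. Each of the other terms is at most $CL^{q/\gamma-p}$. For such a term, $x$ receives at least $cL^{1/\alpha}$ visits with $\nu_k\le CL^{1/(\alpha\beta)}$, namely the later half of those counted by $z_L(x)$. By \eqref{count}, for each $L$ the expected number of such $x$ is at most $CS_n$. As $q<\gamma p$, we conclude that $\Psi\le CS_n$.

Let $N^*(x)$ be the value of $N_k$ at the first $k\ge1$ with $X_k=x$. By \eqref{basic},
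$$\sum_{k\ge1:\,X_k=x}\zeta_k^{-1}N_k^{-2p}\le CN^*(x)^{-p}\sum_{i\ge1}i^{-1-\alpha p}.$$
The expected sum of $N^*(x)^{-p}$ over $x\in\{X_1,\dots,X_n\}$ is at most $2\Psi$, and the lemma follows.
\end{proof}

\begin{corollary}\label{cor}
If $\sup_nS_n<\infty$, the conclusions of Theorem \ref{main}(ii) hold.
\end{corollary}

\begin{proof}
Let $A$ be a set of vertices, and let $Z^*$ be the maximum of $Z_n$ over the vertices within distance $1$ of $A$. We have $(a+Z_n)\lambda_n=m_nN_n$, and the sum of this function over the visited sites of $A$ is at most $Cn(Z^*)^{2\alpha-1}$. H\"older's inequality then gives
\begin{equation}\label{holder}
\Big(\frac1n\sum_{x\in A}Z_n(x)\Big)^{\beta+1}\le C\,\cE_n\,\frac{Z^*}n.
\end{equation}
With $A=G$ this proves the first claim. The second follows from Lemma \ref{volume}, because $N_k\le Cn$ for $k\le n$ and $\zeta_k\le2$ at a first visit.
\end{proof}

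\section{Almost sure condensation}\label{sec-cond}

By Corollary \ref{cor}, the following result implies Theorem \ref{main}(ii).

\begin{theorem}\label{bounded}
For suitable $\alpha_0$ and $a_0$, assumption \eqref{hyp} implies $\sup_nS_n<\infty$.
\end{theorem}

\subsection{Small initial weights}
By \eqref{basic}, $\nu_k^{-\beta}\le C/N_k$. So Lemma \ref{volume}, with $b=1/2$, shows that the times with $N_k>K_0$ contribute at most $CK_0^{-1/2}S_n$ to $S_n$. Fix $K_0$, independently of $a$, so that this is at most $S_n/2$. Call a time $k\ge1$ \emph{low} if $N_k\le K_0$, and let $L_n$ be the number of low times up to $n$. Then
\begin{equation}\label{low}
S_n\le C\,\E L_n.
\end{equation}

Each vertex is visited at no more than $(2K_0)^{1/\alpha}$ low times. If a vertex other than $X_0$ is visited at a low time, then its first visit is low too. Given $\cF_k$, with $k\ge1$, the probability that $k+1$ is a low first visit is at most
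$$Da^\alpha\one_{\{M_k\le K_0\}}N_k^{-1}\le Ca^\alpha\zeta_k^{-1}N_k^{-1}.$$
Lemma \ref{volume} and \eqref{low} now give $S_n\le C+Ca^\alpha S_n$. This proves Theorem \ref{bounded} when $a$ is small.

\subsection{Exponents close to one}
In the rest of this section $a=1$, $\alpha\ge9/10$, and constants depend only on $D$. We first check that \eqref{low} holds uniformly in $\alpha$.

\begin{lemma}\label{unif}
If $2(\beta-1)\le p\le1/2$, then $\E\sum_{k=1}^nM_k^{-1}N_k^{-p}\le CS_n/p$.
\end{lemma}

\begin{proof}
We have $\E_k[M_{k+1}^{-1}N_{k+1}^{-p}]\le DN_k^{-1}M_k^{-p}$. This is at most $\frac12M_k^{-1}N_k^{-p}$ if $M_k\le N_k/(4D^2)$, and at most $C\nu_k^{-1-p}$ otherwise. By \eqref{count}, $\E\sum_{k\le n}\nu_k^{-1-p}\le CS_n/(1+p-\beta)$.
\end{proof}

Taking $p=1/2$, we can fix $K_0=K_0(D)$ so that \eqref{low} holds with $C=C(D)$. Set $R:=2D+3$.

We shall see that after each low time the walk has a good chance to reach a heavy vertex nearby. It must then come down again before the next low time. The following proposition says that such round trips are few compared with $S_n$.

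\begin{proposition}\label{ascent}
There is $C=C(D)$ such that for every $K\ge C$ the following holds when $\alpha$ is close enough to $1$, depending on $D$ and $K$. Let $\cT$ be a set of low times with $\{k\in\cT\}\in\cF_k$. Suppose that on $\{k\in\cT\}$,
$$\P\big(\exists j>k:\ M_j\ge K\text{ and }X_k,\dots,X_j\in B(X_k,R)\ \big|\ \cF_k\big)\ge p>0.$$
Then
$$\E\,|\cT\cap[1,n]|\le\frac Cp\Big(1+\frac{S_n}{\sqrt{\log K}}\Big).$$
\end{proposition}

\begin{proof}
Fix $n$, and put $\Lambda:=\sqrt{\log K}$, which is large.

\smallskip\noindent\emph{Step 1: windows.}
A window is an interval $[i,j]$ which starts at a time $i\in\cT$, $i<n$. It ends at the first $j>i$ such that $M_j\ge K$, or $X_j\notin B(X_i,R)$, or $j=n$. It is \emph{successful} if $M_j\ge K$. The first window starts at $\min\cT$. Each later one starts at the first time of $\cT$ that is not before the end of the previous one.

Let $J$ be the number of successful windows. A window contains at most $C$ low times, and only the last window can be cut short by the time $n$. Hence $\E|\cT\cap[1,n]|\le C(1+\E J)/p$, and it suffices to prove
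\begin{equation}\label{goal}
\E J\le2+CS_n/\Lambda.
\end{equation}

\smallskip\noindent\emph{Step 2: a network.}
We work on the finite graph $B(X_0,n+2)$. Let $\ell(s):=(s\wedge K)^{-1/2}$ and $\ell_*:=K^{-1/2}$. Put $\mu_k(x):=m_k(x)-1$ and
$$\rho_k(x):=\Lambda+K\cdot\#\{\text{successful windows $[i,j]$ with $j\le k$ and $X_j=x$}\}.$$
For a function $f$ on the vertices, let
\begin{multline*}
Q_k(f):=\sum_{\{x,y\}:\,x\sim y}m_k(x)m_k(y)(f(x)-f(y))^2\\
+\Lambda\sum_x\mu_k(x)\big(f(x)-\ell(N_k(x))\big)^2+\sum_x\rho_k(x)(f(x)-\ell_*)^2.
\end{multline*}
Let $P_k$ be the minimum of $Q_k$ and $f_k$ the minimizer. It solves (omitting the index $k$)
\begin{equation}\label{EL}
\sum_{y\sim x}m(y)(f(y)-f(x))=\Lambda\Big(1-\frac1{m(x)}\Big)\big(f(x)-\ell(N(x))\big)+\frac{\rho(x)}{m(x)}(f(x)-\ell_*).
\end{equation}
By the maximum principle $\ell_*\le f_k\le1$, and the minimizer decreases if the targets $\ell(N(x))$ are lowered. Define
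\begin{gather*}
q_k:=\frac{f_k(X_k)}{\ell(N_k)},\qquad U_k:=\Lambda\Big(1-\frac1{M_k}\Big)\frac{q_k-1}{N_k},\\
R_k:=\Lambda\sum_{z\sim X_k}\mu_k(z)\Big[\big(f_k(z)-\ell(N_{k-1}(z))\big)^2-\big(f_k(z)-\ell(N_k(z))\big)^2\Big].
\end{gather*}
We have $|U_k|+|R_k|\le C\Lambda$, because $q_k\le\sqrt{N_k}$, $\mu_k(z)\le 2N_k(z)$ and $|\ell'(s)|\le s^{-3/2}$. Our potential is
$$\Phi_k:=\log f_k(X_k)-P_k-R_k+U_k.$$
We will show that whenever $[k,k+1]$ is not contained in a window,
\begin{equation}\label{drift}
\E_k[\Phi_{k+1}-\Phi_k]\le C(e_k+\E_ke_{k+1}),
\end{equation}
where
$$e_k:=\frac{N_k\wedge K}{\Lambda M_kN_k}+\Lambda\Big(\frac1{M_k\sqrt{N_k}}+d_k+\frac{\one_{\{N_k\le K+1\}}}K+\frac{K\one_{\{N_k>K\}}}{N_k\nu_k}\Big)+\frac{\rho_k(X_k)-\Lambda}{M_kN_k}.$$

Let us first bound these errors. For $\alpha$ close to $1$ we have $K^{\beta-1}\le2$, and $N_k>K$ implies $\nu_k\ge K/4$. By Lemma \ref{unif} with exponent $1/\log K$, the first term has expected sum at most $CS_n(\log K)/\Lambda=C\Lambda S_n$. The second obeys the same bound, by Lemma \ref{unif} with exponent $1/2$ and by \eqref{count}. Each successful window contributes at most $2K\sum_{i^\alpha\ge K}i^{-2\alpha}\le C$ to the sum of the last terms. Thus
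\begin{equation}\label{errors}
\E\sum_{k=1}^ne_k\le C\Lambda S_n+C\,\E J.
\end{equation}

\smallskip\noindent\emph{Step 3: the effect of one visit.}
Fix $k$ as in \eqref{drift}, so that $\rho_{k+1}=\rho_k$. Write
$$x=X_k,\quad y=X_{k+1},\quad f=f_k,\quad m=m_k(y),\quad N=N_{k+1},\quad\theta=1-1/m.$$
Let $\iota_j:=M_j-m_{j-1}(X_j)$, so that $\alpha\zeta_j^{\alpha-1}\le\iota_j\le1$, and put $\iota=\iota_{k+1}$.

We pass from $Q_k$ to $Q_{k+1}$ in two stages. First increase $m(y)$ and $\mu(y)$ by $\iota$, keeping the targets fixed. This gives $Q'=Q_k+\iota\Gamma$, where
$$\Gamma(g):=\sum_{z\sim y}m_k(z)(g(y)-g(z))^2+\Lambda(g(y)-\ell(N))^2.$$
Let $f'=f+h$ be the minimizer of $Q'$, and let $\Delta:=\min Q'-P_k$. Then lower the targets at the neighbours of $y$. Since $Q'(f_{k+1})=P_{k+1}+R_{k+1}$, we get
\begin{equation}\label{stage}
f_{k+1}\le f',\qquad P_k-P_{k+1}\le R_{k+1}-\Delta.
\end{equation}

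Let $\|h\|^2$ be the homogeneous quadratic part of $Q_k(h)$. Then $\Delta=\|h\|^2+\iota\Gamma(f')$. The homogeneous quadratic part of $\Gamma(h)$ is at most $\|h\|^2/m$. The derivative of $Q'$ at $f'$ in the direction $h$ vanishes, so by the Cauchy--Schwarz inequality $\|h\|^2\le\iota\,\Gamma(f')^{1/2}\|h\|/\sqrt m$. Consequently
\begin{equation}\label{hbound}
\Lambda\sum_zm_k(z)h(z)^2\le\|h\|^2\le\frac\Delta m,\qquad\Lambda(f'(y)-\ell(N))^2\le\Gamma(f')\le\frac\Delta\iota.
\end{equation}
Subtract the equations \eqref{EL} at $y$ for $f$ and for $f'$. If $h(y)\ge0$, this gives $Nh(y)\le\sum_{z\sim y}m_k(z)h(z)+2\rho_k(y)/m^2$. Hence
\begin{equation}\label{hy}
h(y)_+\le\Big(\frac\Delta{\Lambda mN}\Big)^{1/2}+\frac{2\rho_k(y)}{m^2N}.
\end{equation}

We also need a multiplicative bound. By the matrix-tree theorem, $f(y)$ is a ratio of two polynomials with nonnegative coefficients in the edge conductances and the weights $\Lambda\mu$ and $\rho$. Both have degree at most one in each variable. If $y$ was visited before, then $\mu_k(y)\ge m/3$, and therefore
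\begin{equation}\label{crude}
f'(y)\le e^{(D+3)/m}f(y).
\end{equation}

\smallskip\noindent\emph{Step 4: proof of \eqref{drift}.}
Put $q^-:=f(y)/\ell(N)$ and $V:=\Lambda\theta(1-q^-)\one_{\{N\le K\}}/N$. We claim that
\begin{align}
\E_k\log\frac{f'(y)}{f(x)}&\le U_k+\tfrac14\E_k\Delta+C(e_k+\E_ke_{k+1}),\label{ia}\\
R_k&\le\E_kV+\tfrac14\E_k\Delta+C(e_k+\E_ke_{k+1}),\label{ib}\\
U_{k+1}+V&\le\tfrac12\Delta+Ce_{k+1}.\label{ic}
\end{align}
Together with \eqref{stage}, these inequalities give \eqref{drift}.

\emph{Proof of \eqref{ia}.} With $u:=f(y)/f(x)$, we have
$$\log\frac{f'(y)}{f(x)}\le u-1+\frac{2h(y)_+}{\ell(N_k)}+\one_{\{q_k<1/2\}}\frac{D+3}{q_km}.$$
If $q_k\ge1/2$, this follows from $\log v\le v-1$. If $q_k<1/2$ and $y$ was visited before, it follows from \eqref{crude}. In the remaining case $m=1$, and we use
$$\log(u+v/q_k)\le u+\log(1/q_k)+v\le u-1+1/q_k+v,\qquad v=h(y)_+/\ell(N_k).$$
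By \eqref{EL} at $x$,
$$\E_ku-1\le U_k-\frac{\Lambda(1-q_k)^2}{3q_kN_k}+\frac{\rho_k(x)}{M_kN_k}.$$
Since $\E_k[1/m]\le D/N_k$ and $\Lambda$ is large, the negative term absorbs the expectation of the term with the indicator. Next, by \eqref{hy},
$$\frac{2h(y)_+}{\ell(N_k)}\le\frac\Delta4+\frac{4(N_k\wedge K)}{\Lambda mN}+\frac{4\Lambda\sqrt{N_k}}{mN}+\frac{4(\rho_k(y)-\Lambda)}{mN}.$$
For the last term we used that $m\ge K$ when $\rho_k(y)>\Lambda$. Finally $\E_k[1/(mN)]\le D/(M_kN_k)$ and $M_{k+1}\le2m$. This proves \eqref{ia}.

\emph{Proof of \eqref{ib}.} Let $t:=\iota_kN_k/N$. Consider the bracket in the definition of $R_k$ at $z=y$. It is at most $\iota_k((1-q^-)/N^2+2/N^3)$ if $N\le K$. It is at most $2\iota_k/N^2$ if $K<N\le K+1$, and it vanishes otherwise. Thus
$$R_k\le\Lambda\,\E_k\Big[\theta t\Big(\frac{1-q^-}N\one_{\{N\le K\}}+2r\Big)\Big],\qquad r:=\Big(\frac1{N^2}+\frac1K\Big)\one_{\{N\le K+1\}}.$$
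Distinguishing the cases $t\le2$ and $t>2$, we get
$$t(1-q^-)\le1-q^-+\frac{(1-q^-)^2}{16}+4\omega(t),\qquad tr\le2r+C\,\frac{\omega(t)}N\one_{\{N\le K+1\}}.$$
On $\{N\le K+1\}$ both $\zeta_k$ and $\zeta_{k+1}$ are bounded in terms of $K$. So, uniformly on $\{N\le K+1,\ \theta>0\}$, as $\alpha\to1$,
$$\iota\to1,\qquad t=(1+o(1))\,\nu_k/\nu^-_{k+1},\qquad1/N=(1+o(1))(\nu_{k+1}^-)^{-\beta}.$$
For $\alpha$ close to $1$ it follows that $\E_k[\theta\omega(t)N^{-1}\one_{\{N\le K+1\}}]\le Cd_k+\E_kr$. Also, on $\{N\le K\}$,
$$\Lambda(1-q^-)^2/N=\Lambda(f(y)-\ell(N))^2\le2\Gamma(f')+2\|h\|^2\le4\Delta.$$
Since $\Lambda r\le Ce_{k+1}$, we obtain \eqref{ib}.

\emph{Proof of \eqref{ic}.} By \eqref{stage}, $q_{k+1}\le f'(y)/\ell(N)$. If $N\le K$, then $\iota\ge1/2$, and \eqref{hbound} gives
$$U_{k+1}+V\le\frac\Lambda{\sqrt N}\Big(|h(y)|+\frac{|f'(y)-\ell(N)|}{m^2}\Big)\le\frac{3\sqrt{\Lambda\Delta}}{m\sqrt N}\le\frac\Delta2+\frac{C\Lambda}{m^2N}.$$
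If $N>K$, then $V=0$ and $\iota\ge\alpha\nu_{k+1}/N$, so that
$$U_{k+1}\le\frac{\Lambda\sqrt K\,(f'(y)-\ell_*)}N\le\frac1N\Big(\frac{\Lambda K\Delta}\iota\Big)^{1/2}\le\frac\Delta2+\frac{C\Lambda K}{N\nu_{k+1}}.$$

\smallskip\noindent\emph{Step 5: the gain in a window.}
Let $[i,j]$ be a window. Since $i$ is low, $M_i\le2K_0<K$ and $\rho_i(X_i)=\Lambda$. So \eqref{EL} gives
$$f_i(X_i)\ge\frac{\Lambda\,\ell(K_0)}{3(K_0+\Lambda)}\ge c.$$
During the window all weights increase, and at most $C$ targets change. A change of the target at $z$ lowers the corresponding term of $Q_i(f_j)$ by at most $\Lambda\mu_i(z)/N_i(z)\le2\Lambda$. Hence
$$P_i\le Q_i(f_j)\le P_j+C\Lambda-K(f_j(X_j)-\ell_*)^2\one_{\{M_j\ge K\}}.$$
For all $v>0$ we have $\log v-K(v-\ell_*)^2\le-\frac12\log K+\frac14$. Therefore
$$\Phi_j-\Phi_i\le C\Lambda-\tfrac12(\log K)\one_{\{M_j\ge K\}}.$$

The expected number of windows is at most $\E L_n$, which is at most $CS_n$ by \eqref{count}. Combining this with \eqref{drift} and \eqref{errors}, we get
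$$\E\Phi_n-\E\Phi_1\le C\Lambda S_n-(\tfrac12\log K-C)\,\E J.$$
Now $\Phi_1\le C\Lambda$ and $P_n\le Q_n(\ell_*)\le\Lambda K^{\beta-1}\cE_n$. By \eqref{count}, $\E\Phi_n\ge-\frac12\log K-C\Lambda S_n$. This proves \eqref{goal}.
\end{proof}

\subsection{Traps, and end of the proof of Theorem \ref{bounded}}\label{sec-trap}
We use the following theorem of Volkov \cite[Theorem 1.1]{V}, in the form given by Bena\"im and Tarr\`es \cite[Theorem 4]{BT}. Let $A$ be an induced complete multipartite subgraph with parts $A_1,\dots,A_k$, $k\ge2$, and with outer boundary $\partial A$. Suppose that for each $y\in\partial A$ there are $i$ and $z\in A\setminus A_i$ such that $y$ has no neighbour in $A_i\cup\{z\}$. Then the linearly reinforced walk, with any starting point and any positive initial weights, eventually stays in $A\cup\partial A$ with positive probability.

\begin{lemma}\label{trap}
Let $\alpha=1$. For every $K$ there is $p>0$, depending only on $D$ and $K$, with the following property. If $Z_k\le K$ on $B(X_k,R)$, then with conditional probability at least $p$ the walk never leaves $B(X_k,R-1)$ after time $k$.
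\end{lemma}

\begin{proof}
Let $x=X_k$. The clique number of $B(x,r)$ is nondecreasing in $r\ge1$ and lies in $[2,D+1]$. So it takes the same value $l$ at $r$ and at $r+2$, for some $r\le2D-1$. Extend an $l$-clique of $B(x,r)$ to a maximal induced complete $l$-partite subgraph $A$. Then $A\cup\partial A\subset B(x,r+2)\subset B(x,R-2)$.

A vertex $y\in\partial A$ cannot have a neighbour in every part, since this would create an $(l+1)$-clique. So it has no neighbour in some $A_i$. By maximality it also misses a vertex of $A\setminus A_i$.

Apply the quoted theorem to the graph $B(x,R-1)$. There is a finite path in this graph after which the walk on it stays in $A\cup\partial A$ with positive probability. The walk on $G$ follows the same path with positive probability, and it has the same transition probabilities from $A\cup\partial A$. So the probability in the lemma is positive. It depends only on the rooted ball $B(x,R)$ with its local times, and there are finitely many of these up to isomorphism.
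\end{proof}

\begin{proof}[Proof of Theorem \ref{bounded} for $a=1$]
Put $K_1:=2K_0$, so that $m_k\le K_1$ on $B(X_k,1)$ at every low time $k$. We will choose $K_1<K_2<\dots<K_{R+1}$ in this order. Say that a low time $k$ has type $r\in\{2,\dots,R\}$ if $r$ is the least integer such that $m_k>K_r$ somewhere in $B(X_k,r)$. If there is no such $r\le R$, say that $k$ has type $R+1$.

We claim that the times of type $r$ satisfy the hypothesis of Proposition \ref{ascent} with $K=K_r$, and with a number $p=p_r$ depending only on $D$ and $K_{r-1}$.

Let $r\le R$. The walk can make $r-1$ steps along a geodesic towards a vertex of weight larger than $K_r$, and then jump to its heaviest neighbour. This has probability at least $(D(K_{r-1}+1))^{-R}$.

Let $r=R+1$. Then $Z_k\le K_R^2$ on $B(X_k,R)$. Let $2p_r$ be the corresponding bound in Lemma \ref{trap}. For each of the finitely many configurations, the probability to stay in $B(X_k,R-1)$ for the next $\lceil K_r^2\rceil D^{R+1}$ steps is continuous in $\alpha$. So it is at least $p_r$ when $\alpha$ is close to $1$. On this event some vertex reaches weight $K_r$. This proves the claim.

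By \eqref{low} and Proposition \ref{ascent},
$$S_n\le C\sum_{r=2}^{R+1}\frac1{p_r}\Big(1+\frac{S_n}{\sqrt{\log K_r}}\Big).$$
Choose each $K_r$ so large that $C/(p_r\sqrt{\log K_r})\le1/(2R)$, and then choose $\alpha_0$. We obtain $S_n\le C'+S_n/2$, with $C'$ independent of $n$.
\end{proof}

\section{The limiting differential equation}\label{sec-ode}

From now on we only assume that $\sup_nS_n<\infty$, and constants may depend on $a$, $\alpha$ and $D$. By \eqref{count} and Lemma \ref{volume},
\begin{equation}\label{sums}
\E\sum_{k\ge1}N_k^{-\beta-1}<\infty,\qquad\text{and a.s.}\quad\sum_{k\ge1}\zeta_k^{-1}N_k^{-b}<\infty\quad\text{for all }b>0.
\end{equation}

\subsection{Local clocks}
For $k\ge1$, the \emph{remaining clock} of a vertex $x$ is
$$\sigma_k(x):=\sum_{j\ge k}\frac{\one_{\{X_j=x\}}}{M_jN_j}.$$
We write $\sigma_k:=\sigma_k(X_k)$. At every visit $j\ge k$ to $X_k$ we have $N_j\ge\max(N_k,M_j/2)$. Since $2\alpha>1$, this gives
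\begin{equation}\label{typeI}
\sigma_k\le CN_k^{-1/(\alpha\beta)}.
\end{equation}
Let $W(z):=\sum_{i=0}^{z-1}1/w(i)=z^{1-\alpha}/(1-\alpha)+O(1)$.

\begin{lemma}\label{clock}
For every $\eps>0$ there is an a.s.\ finite random variable $\Xi$ such that the following holds for all $k\ge1$.
\begin{itemize}
\item[(i)] If $y\in B(X_k,1)$ and $l\ge k$, then
$$\Big|W(Z_l(y))-W(Z_k(y))-\sum_{j=k}^{l-1}\frac{\one_{\{X_j\sim y\}}}{N_j}\Big|\le\Xi N_k^\eps.$$
\item[(ii)] If $y\sim X_k$ and $0<\eta\le1$, then
$$(1-\eta)\sigma_k\le\sigma_k(y)+\frac{\Xi N_k^\eps}{\eta\,M_k\,m_k(y)}.$$
\end{itemize}
\end{lemma}

\begin{proof}
(i) The expression is a martingale in $l$ with bounded increments. At any stopping time, the conditional expectation of its remaining quadratic variation is at most $\sum_iw(i)^{-2}<\infty$. Iterating Doob's inequality, we see that given $\cF_k$ its supremum has a uniform exponential tail. The claim follows from \eqref{sums} and the Borel--Cantelli lemma.

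(ii) Fix $k$, $y$ and $\eta$. Put $x=X_k$, $Q=M_km_k(y)\le2N_k^2$, and $L=N_k^{4\beta}$. We consider the walk up to a fixed time, on a finite ball that contains it. The bounds will not depend on this time.

For $j\ge k$ let $\cD_j:=\{y\}\cup\{z:m_j(z)\ge L\}$. Let $g_j$ be the Green function with pole $x$ for the conductances $m_j(z)m_j(z')$, vanishing on $\cD_j$. In other words, $g_j$ is the potential of the unit current from $x$ to $\cD_j$, and $g_j=0$ if $x\in\cD_j$. The edge $\{x,y\}$ has conductance at least $Q$, so $0\le g_j\le1/Q$. Since $g_j$ vanishes at vertices of weight at least $L$, its equation then gives
\begin{equation}\label{green}
Q\,g_j(z)\le\min\big(1,(D+1)L/N_j(z)\big).
\end{equation}
As in the proof of \eqref{crude}, and because enlarging $\cD_j$ decreases $g_j$, we have $g_{j+1}\le(1+C/\zeta_{j+1})g_j$.

Set $F_j:=1+\eta Qg_j(X_j)$ and $F'_{j+1}:=1+\eta Qg_j(X_{j+1})$. Both lie in $[1,1+\eta]$. By \eqref{green}, for any $b\in(0,1)$,
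$$\log F_{j+1}-\log F'_{j+1}\le CL^b\zeta_{j+1}^{-1}N_{j+1}^{-b}.$$
The current entering any vertex of $\cD_j$ is at most $1$. Hence
$$\log\E_jF'_{j+1}-\log F_j\le\frac{\eta Q}{M_jN_j}\Big(\one_{\{X_j=y\}}-(1-\eta)\one_{\{X_j=x\}}+2\cdot\one_{\{M_j\ge L\}}\Big).$$
The partial products of $F'_{j+1}/\E_jF'_{j+1}$, $j\ge k$, form a positive martingale with mean one. It stays below $N_k^{\beta+2}$, except with conditional probability at most $N_k^{-\beta-2}$. When it does, summing the last two displays and letting the final time tend to infinity gives
$$\eta Q\big((1-\eta)\sigma_k-\sigma_k(y)\big)\le C\log(2N_k)+CL^b\sum_{j\ge1}\zeta_j^{-1}N_j^{-b}+2Q\sum_{j\ge1}\frac{\one_{\{M_j\ge L\}}}{\zeta_j\nu_j}.$$
By \eqref{basic}, the last sum is at most $CN_k^{-2}\sum_j\zeta_j^{-1}N_j^{-1/(2\beta)}$. If $4\beta b\le\eps$, the right-hand side is therefore at most $\Xi N_k^\eps$, by \eqref{sums}.

It remains to take a union bound over $y$ and over the dyadic values $\eta\in[N_k^{-2}/2,1]$, and to apply the Borel--Cantelli lemma. For $\eta\le N_k^{-2}$ the claim is trivial, since $\sigma_k\le C$. The finitely many exceptional $k$ are absorbed in $\Xi$.
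\end{proof}

\subsection{The equation}
We now observe each vertex at the moment when its own remaining clock falls below $s$. Call a time $k\ge1$ \emph{$s$-early} if $\sigma_k>s$. At each vertex, the $s$-early visits form an initial segment of the visits made after time $0$. By \eqref{basic} and \eqref{typeI}, an $s$-early time satisfies
\begin{equation}\label{early}
M_k\le2N_k\le Cs^{-\alpha\beta},\qquad\zeta_k\le Cs^{-\beta}.
\end{equation}
We write $A\prec B$ if a.s., for every $\eps>0$, the bound $A\le s^{-\eps}B$ holds for all small enough $s$, uniformly in the vertices and times involved. Thus $\Xi N_k^\eps$ in Lemma \ref{clock} can be replaced by a term $\prec1$ when $k$ is $s$-early.

Let $k$ be $s$-early and $y\sim X_k$. Put $Q=M_km_k(y)$ and $\delta_k(y):=(s/Q)^{1/2}+1/Q$. Lemma \ref{clock}(ii), with $\eta=\min(\frac12,(Qs)^{-1/2})$, gives
\begin{equation}\label{sync}
s-\sigma_k(y)\prec\delta_k(y),\qquad\text{and}\qquad\sigma_k-s\prec\delta_k(y)\quad\text{if }\sigma_k(y)\le s.
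\end{equation}
Next apply Lemma \ref{clock}(i) from the first positive time at which $X_k$ is visited. Each earlier visit to $X_k$ contributes at least $1/N_k$ to the sum, and $\zeta_k/N_k=M_k/\nu_k$. Hence
\begin{equation}\label{feed}
M_k/\nu_k\prec m_k(y)^{1/\gamma}.
\end{equation}

\begin{lemma}\label{level}
If $k$ is $s$-early and $y\sim X_k$, then $s\nu_k\prec1$ and $(M_k+m_k(y))\,\delta_k(y)\prec1$.
\end{lemma}

\begin{proof}
Fix $\eps>0$. Suppose that $s$ is small, $k$ is $s$-early and $s\nu_k\ge s^{-\eps}$. Let $y$ be the heaviest neighbour of $X_k$, so that $m_k(y)\ge\nu_kM_k^{1/\gamma}/D$. Then $\delta_k(y)\le Cs^{1+\eps/2}$, and \eqref{sync} gives $\sigma_k(y)>s/2$. The last visit $j<k$ to $y$ is therefore $(s/2)$-early, and $M_j=m_k(y)$. By \eqref{feed} at time $j$ and by \eqref{early},
$$\nu_k\le DM_j/M_k^{1/\gamma}\prec\nu_j,\qquad M_j/M_k\ge\nu_k\zeta_k^{-1/\beta}/D\ge cs^{-\eps}.$$
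If initially $s\nu_k\ge s^{-2\eps}$, this step can be repeated any fixed number of times, provided $s$ is small. That contradicts the bound on $M$ in \eqref{early}. So $s\nu_k\prec1$.

For any $y\sim X_k$ we have $m_k(y)/M_k\le N_k/M_k\le\nu_k$, and $M_k/m_k(y)\prec\nu_k$ by \eqref{feed}. The second claim follows.
\end{proof}

Let $z_s(x)$ be the number of $s$-early visits to $x$. By \eqref{early} and \eqref{sums},
\begin{equation}\label{support}
z_s(x)\le Cs^{-\beta},\qquad\#\{x:z_s(x)\ge1\}\prec1.
\end{equation}

\begin{proposition}\label{integral}
We have
$$\Big|z_s(x)^{1-\alpha}-(1-\alpha)\sum_{y\sim x}\int_s^\infty z_r(y)^\alpha\,dr\Big|\prec1.$$
\end{proposition}

\begin{proof}
Let $T_s(y)$ be the sum of $1/N_j$ over the $s$-early visits $j$ to $y$. The number $1/N_j$ is $M_j$ times the decrease of the clock of $y$ at time $j$. Since $\sigma_1(y)\le C$, it follows that $T_s(y)=\int_s^\infty z_r(y)^\alpha dr+O(1)$. So we must compare $W(z_s(x))$ with $\sum_{y\sim x}T_s(y)$.

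Suppose that $z_s(x)\ge1$, and let $i$ and $k$ be the first and last $s$-early visits to $x$. By Lemma \ref{clock}(i),
$$W(z_s(x))-\sum_{j=i}^{k-1}\frac{\one_{\{X_j\sim x\}}}{N_j}\prec1.$$
The visits to a neighbour $y$ before time $k$ which are not $s$-early use at most $(s-\sigma_k(y))_+$ of its clock. So they contribute at most $m_k(y)(s-\sigma_k(y))_+$ to the sum. This is $\prec1$ by \eqref{sync} and Lemma \ref{level}. Thus $W(z_s(x))-\sum_{y\sim x}T_s(y)\prec1$.

For the converse, let $k^+\in[1,\infty]$ be the first visit to $x$ which is not $s$-early. Apply Lemma \ref{clock}(i) from the first $s$-early visit to a neighbour of $x$. It shows that the times before $k^+$ contribute to $\sum_{y\sim x}T_s(y)$ at most $W(z_s(x))$, up to an error $\prec1$.

Split the $s$-early visits to $y$ after $k^+$ into $O(\log(1/s))$ groups of consecutive visits, in each of which $M$ varies by a factor at most $2$. Let $j$ be the first time of a group. The group contributes at most $2M_j(\sigma_j-s)+1$ to $T_s(y)$. Since $\sigma_j(x)\le s$, this is $\prec1$ by \eqref{sync} and Lemma \ref{level}.
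\end{proof}

Now put $s=e^{-t}$ and define
$$Y_x(t):=(1-\alpha)s^\kappa\sum_{y\sim x}\int_s^\infty z_r(y)^\alpha\,dr,\qquad F_x:=-\kappa Y_x+(1-\alpha)\sum_{y\sim x}Y_y^\gamma.$$
The functions $Y_x$ are continuous and piecewise $C^1$. By Proposition \ref{integral},
\begin{equation}\label{Yz}
|Y_x(t)-s^\kappa z_s(x)^{1-\alpha}|\prec s^\kappa.
\end{equation}
By \eqref{support}, $Y$ is uniformly bounded for large $t$, and its support has size $e^{o(t)}$. Differentiating, and using $\kappa+1=\gamma\kappa$ and $\gamma>1$, we get a.s.
\begin{equation}\label{ode}
\dot Y_x=F_x+\xi_x,\qquad\sum_x|\xi_x(t)|\le e^{-\kappa t+o(t)}.
\end{equation}

\subsection{Approach to equilibria}

\begin{lemma}\label{equil}
Almost surely, $H(t):=\sum_xY_x(t)^{\gamma+1}$ is bounded and $\sup_x|F_x(t)|\to0$.
\end{lemma}

\begin{proof}
Let
$$\cJ:=\frac{\kappa\gamma}{\gamma+1}H-\frac{1-\alpha}2\sum_x\sum_{y\sim x}Y_x^\gamma Y_y^\gamma.$$
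By \eqref{ode} and the identity $\kappa(\gamma-1)=1$,
$$\dot{\cJ}=-\gamma\sum_xY_x^{\gamma-1}F_x^2+O(e^{-\kappa t/2}),\qquad\dot H=H-2(\gamma+1)\cJ+O(e^{-\kappa t/2}).$$
The first relation shows that $\cJ$ has a limit in $[-\infty,\infty)$. Since $H\le e^{o(t)}$, the second gives
$$H(t)=2(\gamma+1)\int_t^\infty e^{t-r}\cJ(r)\,dr+o(1).$$
As $H\ge0$, the limit of $\cJ$ is finite. Hence $H$ is bounded and $\int^\infty\sum_xY_x^{\gamma-1}F_x^2\,dt<\infty$.

The functions $F_x$ are uniformly Lipschitz for large $t$. Suppose that $|F_x(t)|\ge\delta$ at a large time $t$. Then $|F_x|\ge\delta/2$ on $[t,t+c\delta]$. If $F_x$ is negative there, then $Y_x\ge\delta/(2\kappa)$. If it is positive, then $Y_x\ge c'\delta^2$ on the second half of the interval, by \eqref{ode}. In both cases the interval contributes a fixed positive amount to the convergent integral. This cannot happen at arbitrarily large times.
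\end{proof}

\section{The case of the VRRW on $\ZZ^d$}\label{sec-Zd}

Let $G=\ZZ^d$, with canonical basis $e_1,\dots,e_d$. Lemma \ref{equil} still allows the bumps of $Y$ to drift slowly to infinity. We exclude this by reflection.

\begin{proposition}\label{confine}
Almost surely, $\displaystyle\lim_{r\to\infty}\limsup_{t\to\infty}\sup_{|x|>r}Y_x(t)=0$.
\end{proposition}

For $h\in\ZZ$, let $\Omega_h:=\{x:x_1<h\}$, and let $x^*$ be the mirror image of $x$ in the hyperplane $\{x_1=h\}$. Below, $o(1)$ denotes a term that tends to $0$ as $t\to\infty$, uniformly in $x$ and $h$.

\begin{lemma}\label{left}
There is $c_0\in(0,\kappa)$, depending only on $\alpha$ and $d$, such that if $x\in\Omega_h$ and $Y_{x^*}\le2Y_x$, then
$$c_0Y_x\le(1-\alpha)\sum_{y\sim x,\ y\in\Omega_h}Y_y^\gamma+o(1).$$
\end{lemma}

\begin{proof}
By Lemma \ref{equil}, for all $z$ and $z'\sim z$,
$$Y_z\le C\sum_{y\sim z}Y_y^\gamma+o(1),\qquad Y_{z'}^\gamma\le CY_z+o(1).$$
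If all neighbours of $x$ lie in $\Omega_h$, the first bound suffices. Otherwise the only neighbour outside is $p=x+e_1$. The neighbours of $p$ are $x$, $x^*$, and the points $y+e_1$ with $y=x\pm e_i\in\Omega_h$, $i\ge2$. By the second bound,
$$Y_{y+e_1}^\gamma\le CY_y+o(1),\qquad Y_x^\gamma+Y_{x^*}^\gamma\le CY_{x-e_1}+o(1).$$
The first bound at $p$ then gives $Y_p\le C\sum_{y\sim x,\,y\in\Omega_h}Y_y+o(1)$. Insert this in the first bound at $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{confine}]
Fix $\eta\in(0,1)$ with $2d\eta^\gamma\le c_0\eta/4$. Let $t_0$ be large, and choose $h_0$ so that $Y(t_0)$ is supported in $\Omega_{h_0}$. Put $\theta(t):=e^{-(\kappa-c_0)(t-t_0)}$. We claim that for all $h\ge h_0$, $x\in\Omega_h$ and $t\ge t_0$,
\begin{equation}\label{barrier}
\Delta_x:=(1-\theta)Y_x+\theta\eta-Y_{x^*}>0.
\end{equation}

At time $t_0$ we have $\Delta_x=\eta$. On a bounded time interval $Y$ is supported in a finite set, so $\Delta_x=\theta\eta$ for all but finitely many $x$. If \eqref{barrier} fails for some $h$, there is therefore a first time $t>t_0$ at which some $\Delta_x$ vanishes. At this time $\Delta_y\ge0$ on $\Omega_h$, and by convexity
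$$Y_y^\gamma-Y_{y^*}^\gamma\ge\theta\,(Y_y^\gamma-\eta^\gamma)\qquad\text{for all }y\in\Omega_h.$$
A neighbour of $x$ on the hyperplane contributes equally to $F_x$ and $F_{x^*}$. By \eqref{ode} and Lemma \ref{equil}, $\dot Y_x=o(1)$ and $|\xi_x|+|\xi_{x^*}|=o(1)\,\theta$, uniformly in $t_0\ge0$. Using $Y_x-Y_{x^*}=\theta(Y_x-\eta)$, we find that the left derivative of $\Delta_x$ at $t$ satisfies
\begin{align*}
\dot\Delta_x/\theta&\ge(1-\alpha)\sum_{y\sim x,\ y\in\Omega_h}(Y_y^\gamma-\eta^\gamma)-c_0(Y_x-\eta)-o(1)\\
&\ge(1-\alpha)\sum_{y\sim x,\ y\in\Omega_h}Y_y^\gamma-c_0Y_x+\tfrac34c_0\eta-o(1).
\end{align*}
If $Y_x\le\eta/2$, this is at least $c_0\eta/4-o(1)$. If $Y_x>\eta/2$, then $Y_{x^*}\le2Y_x$, and the same lower bound follows from Lemma \ref{left}. So the left derivative is positive when $t_0$ is large. This is impossible at a first zero, and \eqref{barrier} is proved.

Let $x_1\ge h_0+r$. Applying \eqref{barrier} with $h=x_1-j$ gives $Y_x\le Y_{x-2je_1}+\theta$ for $1\le j\le r$. Hence
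$$Y_x(t)\le(H(t)/r)^{1/(\gamma+1)}+\theta(t).$$
Since $H$ is bounded, and the same argument applies in all $2d$ directions, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
By Theorem \ref{bounded}, the results of the last two sections apply.

Fix $\delta>0$, and suppose that $Z_n(x)\ge\delta n$ with $n$ large. Each visit to $x$ during $[1,n]$ uses at least $cn^{-2\alpha}$ of its clock. So for $s=c\delta n^{1-2\alpha}/3$ we have $z_s(x)\ge\delta n/3$. By \eqref{Yz}, $Y_x(\log(1/s))$ is then bounded below by a positive constant independent of $n$ and $x$. By Proposition \ref{confine}, there is a.s.\ a finite $r_\delta$ such that
\begin{equation}\label{outside}
Z_n(x)<\delta n\qquad\text{for all }|x|>r_\delta\text{ and all large }n.
\end{equation}
Together with \eqref{holder} and the boundedness of $\cE_n$, this proves the second assertion of (i).

By \eqref{outside} and part (ii), there are a random $\delta>0$ and a random finite set $A$ such that $\max_{x\in A}Z_n(x)\ge\delta n$ for all large $n$. Now fix two neighbours $x$ and $y$. Since $N_j\le Cn^\alpha$ for $j\le n$, Lemma \ref{clock}(i) shows that
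$$W(Z_n(y))\ge c\,Z_n(x)\,n^{-\alpha}-O(1).$$
So for large $n$, $Z_n(x)\ge\delta n$ implies $Z_n(y)\ge\delta'n$, with $\delta'>0$ independent of $n$. Iterating this along paths from the points of $A$ to a given site proves the first assertion.
\end{proof}

\end{document}
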